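# Perfect $L_p$ Sampling in Optimal Space with Logarithmic Update Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $p>0$ we give a perfect $L_p$ sampler for turnstile streams with worst-case update time $O(\log n)$, independent of the failure probability $\delta$. It uses no random oracle. For $0<p<2$ it uses $O(\log^2 n\log(1/\delta))$ bits, which removes the $(\log\log n)^2$ factor of earlier perfect samplers and matches the known lower bound. For constant $\delta$ it uses $O(\log^3 n)$ bits when $p=2$ and $O(n^{1-2/p}\log^2 n)$ bits when $p>2$. For $p\le2$ the query time is polylogarithmic.

## 1. Results

A vector $x\in\mathbb Z^n$, initially zero, receives at most $n^{C_0}$ updates $x_i\leftarrow x_i+\Delta$ with $|\Delta|\le n^{C_0}$. The stream is fixed in advance and ends with $x\neq0$. Put
$$\mu_x(i)=|x_i|^p/\|x\|_p^p,\qquad L=\lceil\log_2 n\rceil .$$
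A *perfect $L_p$ sampler* reports FAIL with probability at most $\delta$. Conditioned on not failing, its output is within total variation distance $n^{-C}$ of $\mu_x$.

The number $p>0$ and the integers $C_0,C\ge1$ are arbitrary constants, and $O(\cdot)$ may depend on them. We use a word RAM with $\Theta(\log n)$-bit words, with $p$ available to $O(\log n)$ bits. Space includes all stored randomness.

### Previous work

| Range | Source | Bits | Update time |
|---|---|---|---|
| $p<2$ | Jayaram–Woodruff [JW] | $O(\log^2n\,(\log\log n)^2\log\frac1\delta)$ | $\mathrm{poly}(n)$ |
| $p<2$ | Swartworth–Woodruff–Zhou [SWZ] | $O(\log^2n\,(\log\log n)^2\log\frac1\delta)$ | $\mathrm{polylog}(n)$ |
| $p<2$ | **This paper** | $O(\log^2n\log\frac1\delta)$ | $O(\log n)$ |
| $p=2$ | [JW] | $O(\log^3n\log\frac1\delta)$ | $\mathrm{poly}(n)$ |
| $p=2$ | Woodruff–Zhou [WZ] | $\tilde O(\log^3n\log\frac1\delta)$ | expected $\mathrm{polylog}(n)$ |
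| $p=2$ | **This paper** | $O(\log^3n\log\frac1\delta)$ | $O(\log n)$ |
| $p>2$ | Woodruff–Xie–Zhou [WXZ] | $n^{1-2/p}\,\mathrm{polylog}(n)\log\frac1\delta$ | no fast bound stated |
| $p>2$ | **This paper** | $O(n^{1-2/p}\log^2n\log^{2/p}\frac1\delta)$ | $O(\log n)$ |

Kapralov et al. [KNPWWY] proved that finding any element of the support of $x$ with probability $1-\delta$ requires
$$\Omega\big(\min\{n,\ \log(1/\delta)\log^2(n/\log(1/\delta))\}\big)\tag{1}$$
bits. A linear sketch for $L_p$ sampling needs $\Omega(\log^2n)$ rows when $p=2$ [SW], and $\Omega(n^{1-2/p}\log n)$ rows when $p>2$ [WXZ].

### New results

Define
$$B_p(\lambda)=\begin{cases}\lambda,&p<2,\\ \lambda\log n,&p=2,\\ n^{1-2/p}\lambda^{2/p},&p>2.\end{cases}$$

**Theorem 1.** For every integer $1\le\lambda\le CL$ there is a one-pass algorithm that uses $O(B_p(\lambda)\log^2n)$ bits, has worst-case update time $O(\log n)$, and has query time $B_p(\lambda)\,\mathrm{polylog}(n)$. It fails with probability at most $2^{-\lambda}$. Conditioned on not failing, it outputs $\lambda$ indices whose joint law is within total variation distance $n^{-C}$ of $\mu_x^{\otimes\lambda}$.

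**Corollary 2.** Let $0\le\delta\le1/3$ and $\lambda_\delta=\min\{\log(1/\delta),\log n\}$. There is a perfect $L_p$ sampler with $O(B_p(\lambda_\delta)\log^2n)$ bits and worst-case update time $O(\log n)$. For $0<p<2$, the space complexity of perfect $L_p$ sampling is $\Theta(\lambda_\delta\log^2n)$.

*Proof.* If $\delta\ge n^{-C}$, take $\lambda=\lceil\log_2(1/\delta)\rceil$ and keep the first sample. Otherwise, apply Theorem 1 with $C+1$ in place of $C$ and $\lambda=(C+1)L$, and output index 1 instead of FAIL. The lower bound is (1) with error probability $\delta+n^{-C}$. ∎

Theorem 1 improves the main theorem of [SWZ] in space, in update time, and in the range of $p$. It also improves the query time, since the decoder of [SWZ] examines all $n$ coordinates. In addition, it returns $\lambda$ independent samples rather than one.

Our algorithm maintains a linear sketch with $O(B_p(\lambda)\log n)$ rows. For constant $\delta$ this matches the dimension lower bounds of [SW] and [WXZ]. We do not claim that the update time is optimal, or that the dependence on $\delta$ is optimal when $p\ge2$.

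### Ideas and credit

As in precision sampling [AKO, JST], we scale coordinates by $u^{-1/p}$ for uniform $u$ and look for a large value. The difficulty is that the noise hiding coordinate $i$ depends on $i$. To remove this dependence, [JW] makes polynomially many copies of each coordinate, and [SWZ] simulates the infinite Poisson limit of those copies. Our approach has three parts.

1. **One copy on average suffices.** Each coordinate gets a Poisson(1) number of copies. By Mecke's identity for Poisson processes, the noise seen by a copy has the same law whichever coordinate it comes from.

2. **Counters are read only through sines and cosines.** Acceptance probabilities are then polynomials in a product of cosines. Such products are fooled by Nisan's generator [N] and by limited independence. This avoids the generator of [GKM], which caused the $(\log\log n)^2$ loss. Cosine estimators appear in [KNW], and our inclusion–exclusion argument is in the spirit of [I].

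3. **Heavy coordinates are sampled by a Bernoulli factory** in the sense of [NP]. We therefore need not repeat the sampler $\log(1/\delta)$ times. Power series and rejection were used for perfect sampling in [WXZ].

We also use error-correcting codes to identify indices, as in [GLPS, LNNT], and batched hash evaluation, as in [KNPW].

## 2. Tools

We assume $n$ is large, since otherwise we can store $x$. Put $\gamma=n^{-(C+C_0+4)}$ and $\mathbf i=\sqrt{-1}$. Throughout, $q$ is a prime that is a sufficiently large polynomial in $n$; it is chosen after all other parameters.

We use four known results.

* **Euclidean norm [AMS].** With $O(1)$ words and $O(1)$ update time, one can estimate $\|x\|_2$ within a factor 2 with probability $0.95$.

* **Heavy hitters [LNNT, CCF].** Let $x_{-B}$ be $x$ with its $B$ largest entries in magnitude set to zero. There is a linear sketch with $O(BL)$ words, $O(L)$ update time and $B\,\mathrm{polylog}(n)$ query time that does the following with probability $1-\gamma$. It lists $O(B)$ indices, including every $i$ with $|x_i|>\|x_{-B}\|_2/\sqrt B$. It also estimates each listed coordinate within $\|x_{-B}\|_2/\sqrt B$.

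* **Codes [S].** For some absolute constant $0<\alpha\le1/100$, there are constant-rate binary codes that correct a $9\alpha$ fraction of errors, with linear-time encoding and decoding.

* **Multipoint evaluation [GG].** A polynomial of degree less than $k$ over $\mathbb F_q$ can be evaluated at $k$ points in $k\,\mathrm{polylog}(k)$ time. Processing the points in blocks of $k/\log k$ keeps the workspace at $O(k)$ words.

Direct integration gives
$$\min(1,y^2)\le I_p(y):=\int_0^1\min(1,y^2u^{-2/p})\,du\le\begin{cases}\frac2{2-p}|y|^p,&p<2,\\ \frac1n+y^2\ln n,&p=2,\\ \frac p{p-2}y^2,&p>2.\end{cases}\tag{2}$$

### 2.1 A rough norm estimate

**Lemma 3.** Let $\bar p=\min(p,2)$. With $O(L)$ words and $O(L)$ update time, one can compute $\hat N$ such that $\hat N\le\|x\|_{\bar p}\le O(\hat N)$ with probability $1-\gamma$.

*Proof.* By taking a median of $O(L)$ repetitions and rescaling, it suffices to get a constant-factor estimate with probability $0.85$, in constant space and update time. For $p\ge2$ this is [AMS].

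For $p<2$, take pairwise independent uniform $w_i\in[q]$, where $q\ge\|x\|_p^p$, and put $y_i=x_i(q/w_i)^{1/p}$. By (2),
$$\Pr[\|y\|_2\ge t]\le\mathbb E\sum_i\min(1,y_i^2/t^2)\le\tfrac2{2-p}\|x\|_p^p/t^p .$$
In the other direction, let $t^p=\|x\|_p^p/40$. Then $\Pr[|y_i|\ge t]\ge\min(1,20\mu_x(i))$. Either one of these probabilities is 1 or their sum is at least 20. By Chebyshev's inequality, $\|y\|_2\ge t$ with probability at least $0.95$.

Thus $\|y\|_2=\Theta(\|x\|_p)$ with probability $0.9$. Replace each multiplier $(q/w_i)^{1/p}$ by an integer within a constant factor of it, read from a table indexed by $\lfloor\log_2w_i\rfloor$. This takes constant time [FW]. Apply [AMS] to the resulting vector. ∎

### 2.2 Signs

Let $d=2L$. Let $\phi_1,\dots,\phi_d$ be independent maps $\xi\mapsto a\xi+b$ with $a,b$ uniform in $\mathbb F_q$. For a key $c\in\{0,1\}^d$ and a *row seed* $\xi\in\mathbb F_q$, put
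$$\Phi_c=\phi_1^{c_1}\circ\cdots\circ\phi_d^{c_d},\qquad s_\xi(c)=(-1)^{\Phi_c(\xi)},$$
where field elements are represented by $0,\dots,q-1$. This is Nisan's generator.

The map $\Phi_c$ is affine, and its two coefficients can be computed in $O(L)$ time. After that, the sign of $c$ in any row costs $O(1)$ time.

**Lemma 4.** For any functions $\chi_c:\{\pm1\}\to\mathbb C$ bounded by 1,
$$\mathbb E_\phi\left|\,\mathbb E_\xi\prod_c\chi_c(s_\xi(c))-\prod_c\frac{\chi_c(1)+\chi_c(-1)}2\right|\le\frac{2^{d+1}}{\sqrt q}.$$

*Proof.* Let $E_d$ be the supremum of $\mathbb E_\phi|\mathbb E_\xi\prod_cf_c(\Phi_c(\xi))-\prod_c\mathbb Ef_c|$ over functions $f_c:\mathbb F_q\to\mathbb C$ bounded by 1. Then $E_0=0$.

Splitting on the last bit of $c$ writes the product as $\Gamma_0(\xi)\Gamma_1(\phi_d(\xi))$, where $\Gamma_0,\Gamma_1$ are products of depth $d-1$. Fix $\phi_1,\dots,\phi_{d-1}$. The values $\phi_d(\xi)$ are uniform and pairwise independent. So the average over $\xi$ has mean $\mathbb E\Gamma_0\,\mathbb E\Gamma_1$ and variance at most $1/q$.

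Hence $E_d\le2E_{d-1}+q^{-1/2}$, which gives $E_d\le2^d/\sqrt q$. The bias of the parity of a uniform field element adds at most $2^d/q$. ∎

### 2.3 A Bernoulli factory

**Lemma 5.** There are constants $\epsilon_0,\theta>0$, depending only on $p$, and a procedure that reads independent samples of a real random variable $W$, with the following property. If $\mathbb E[1-\cos W]\le\epsilon_0$, the procedure outputs a bit with mean
$$\tfrac12\big(1+\arg\mathbb Ee^{\mathbf iW}\big)^p\in[\tfrac14,\tfrac34],$$
and the number $\nu$ of samples it reads satisfies $\mathbb Ee^{\theta\nu}\le2$.

*Proof.* Fix a large integer $m=m(p)\ge2$. A *$\sigma$-estimator of $y$* is a procedure that returns $X$ with $|X|\le\sigma$ and $\mathbb EX=y$, and whose number of samples has an exponential tail with constants depending only on $m$.

*Small probabilities.* Suppose a coin has heads probability $\tau\le1/(4m)$. Walk from 0, stepping $+1$ on tails and $-m$ on heads, until first reaching $m$. The steps are bounded and the drift is at least $1/2$, so the stopping time $N$ has an exponential tail. If $j$ heads occurred, then $N=m+(m+1)j$.

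The ballot theorem says that, among the arrangements of $N$ integer steps, each at most 1 and with total $b>0$, a fraction $b/N$ first reach $b$ at the last step. So there are $\frac mN\binom Nj$ stopping sequences of length $N$, all equally likely. Of these, $\frac{2m}{N-1}\binom{N-1}{j-1}$ start with heads. Therefore
$$\Pr[\text{first flip is heads}\mid N]=\frac{2j}{N-1}\le\frac2m .$$
Thus $2j/(N-1)$ is a $(2/m)$-estimator of $\tau$. This is an estimator of the type introduced in [GMS].

*Composition.* Independent estimators can be added and multiplied. Now let $f(y)=\sum_{j\ge1}f_jy^j$ with $|f_j|\le\Gamma$, and suppose we have a $\sigma$-estimator of $y$ with $\sigma\le1/2$. Draw $J\ge1$ with $\Pr[J=j]=2^{-j}$, run the estimator $J$ times, and return $f_J\prod_{l\le J}(2X_l)$. This is a $2\Gamma\sigma$-estimator of $f(y)$. The tail condition holds because a geometric sum of independent variables with exponential tails has an exponential tail.

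*The factory.* One sample of $W$ lets us flip a coin with any one of the probabilities
$$\tau_0=\tfrac12\mathbb E[1-\cos W],\qquad\tau_\pm=\mathbb E\max(0,\pm\sin W).$$
Since $\sin^2W\le2(1-\cos W)$, all three are at most $1/(4m)$ if $\epsilon_0=1/(32m^2)$. Moreover,
$$\arg\mathbb Ee^{\mathbf iW}=\arctan\left((\tau_+-\tau_-)\Big(1+\frac{2\tau_0}{1-2\tau_0}\Big)\right).$$
The series for $y/(1-y)$, $\arctan y$ and $(1+y)^p-1$ have bounded coefficients and no constant term. Composing them gives an $O_p(1/m)$-estimator $X$ of $(1+\arg\mathbb Ee^{\mathbf iW})^p-1$. Choose $m$ so that $|X|\le1/2$, and output 1 with probability $(1+X)/2$. ∎

## 3. The algorithm

### 3.1 Scale and heavy coordinates

Let $\kappa_0$ be one quarter of the length of the interval $\{u>0:|u^{-1/p}-\pi/2|\le\sqrt\alpha\}$, which lies in $(0,1)$. Put $A=16(2+2^{p+2})/\kappa_0$. Choose a constant $\epsilon>0$ with
$$8\epsilon^2\le\alpha,\qquad25\epsilon^2\le\epsilon_0,\qquad(1\pm4\epsilon)^p\in[\tfrac12,\tfrac32].$$

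Run the sketch of Lemma 3. At query time, choose a power of two $T$ with
$$T\le\hat N\,n^{1/p-1/\bar p}(A\lambda)^{-1/p}\le4T,$$
and write $v=x/T$ and $F=\|v\|_p^p$.

Suppose $\hat N$ is correct. Hölder's inequality gives $F\ge A\lambda$. Also $\|v\|_{\bar p}^{\bar p}=O(n^{1-\bar p/p}\lambda^{\bar p/p})$, so (2) gives $\sum_iI_p(v_i)=O(B_p(\lambda))$. We can therefore fix in advance an integer $B=\Theta(B_p(\lambda))$, with $B\le n$, such that
$$\min(B,F)\ge A\lambda,\qquad\sum_iI_p(v_i)\le\epsilon^2B.\tag{3}$$

Also run the heavy-hitters sketch with parameter $B$. By (2) and (3), fewer than $B$ entries of $v$ exceed 1 in magnitude, and $\|v_{-B}\|_2^2\le\epsilon^2B$. So the list contains every $i$ with $|v_i|>\epsilon$, and the estimates satisfy $|\hat v_i-v_i|\le\epsilon$. Let $H$ be the set of listed indices with $|\hat v_i|\ge1/4$. Then
$$|v_i|\le\tfrac12\quad(i\notin H),\qquad|v_i/\hat v_i-1|\le4\epsilon\quad(i\in H).\tag{4}$$
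Statements (3) and (4) hold with probability at least $1-2\gamma$. All randomness below is independent of these two sketches.

### 3.2 Copies

Take a code $\mathrm{Enc}:\{0,1\}^d\to\{0,1\}^R$ that corrects $9\alpha R$ errors. By padding messages, arrange that
$$R=\Theta(L),\qquad R\ge2\lambda,\qquad e^{-\alpha^2R/2}\le\gamma/n^3.\tag{5}$$

Take an integer $Q=\mathrm{poly}(n)$ with $Q\ge R(1+\gamma^{-1-1/p}/p)/\gamma$. For $\ell\in[Q]$, let $a_\ell$ be a multiple of $1/Q$ within $1/Q$ of $(Q/\ell)^{1/p}$, computed by a fixed procedure. If $u\in(0,1]$ and $\ell=\lceil Qu\rceil$, then
$$0<a_\ell\le2u^{-1/p},\qquad\text{and}\qquad|a_\ell-u^{-1/p}|\le\gamma/R\ \text{ when }u\ge\gamma.\tag{6}$$

Put $K=\min(B+1,40R)$ and $k=12RK$. Identify the pairs $(i,j)\in[n]\times\{0,\dots,R\}$ with distinct keys in $\{0,1\}^d$ and with distinct elements of $\mathbb F_q$. Pairs with $j\ge1$ are called *slots*. Let $h$ be a uniformly random polynomial of degree less than $k$ over $\mathbb F_q$, so that its values are $k$-wise independent.

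* The value $h(i,0)$ determines $N_i\in\{0,\dots,R\}$ through a table of thresholds. For $1\le j\le R$, the table makes $\Pr[N_i=j]$ lie in $[e^{-1}/j!-2/q,\ e^{-1}/j!]$. The remaining mass goes to 0.

* The slots $(i,j)$ with $j\le N_i$ are the *copies* of $i$.

* For a copy $c=(i,j)$, the residue $h(i,j)\bmod BQ$ determines a *group* $g\in[B]$ and a *level* $\ell\in[Q]$. We write $c\in g$ and put $z_c=v_ia_\ell$.

The *configuration* $\Pi$ is the list of copies with their groups and levels.

### 3.3 Counters

Let $R'=O(L)$ be the number fixed in Lemma 6 below. For $g,b\in[B]$, $r\in[R]$ and $t\in[R']$, maintain
$$Y_{g,r}=\sum_{c\in g}s_{g,r}(c)z_c,\qquad Z_{g,r}=\sum_{c\in g}\mathrm{Enc}(c)_r\,s'_{g,r}(c)z_c,\qquad V_{t,b}=\sum_{i:\,b_t(i)=b}s''_t(i,0)v_i .$$

All sign functions come from Section 2.2. They share $\phi_1,\dots,\phi_d$ and have independent row seeds. The maps $b_t:[n]\to[B]$ are independent universal hash functions with collision probability at most $2/B$.

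We actually store $QT$ times each counter. This is an $O(L)$-bit integer that is linear in $x$ and does not depend on $T$.

### 3.4 The query

For $y\in[-1,1]^R$, the procedure $\mathrm{Test}(y)$ flips independent $\pm1$ coins with means $y_1,\dots,y_R$. It accepts if their sum has magnitude at least $(1-2\alpha)R$.

Put $M=2B+2^{p+1}\sum_{i\in H}|\hat v_i|^p$. Run trials $g=1,\dots,B$. Trial $g$ takes at most one of the following branches.

* **Light branch, with probability $B/M$.** Form a word whose $r$-th bit is 1 with probability $\sin^2Z_{g,r}$, independently over $r$, and decode it. If the result is a slot $c=(i,j)$ with $i\notin H$, run Test on $(s_{g,r}(c)\sin Y_{g,r})_r$. Return $i$ if it accepts.

* **Heavy branch for $i\in H$, with probability $2^{p+1}|\hat v_i|^p/M$.** Draw $\ell\in[Q]$ uniformly and run Test on $(\sin(a_\ell/2)\cos Y_{g,r})_r$. If it accepts, run the factory of Lemma 5 on the samples
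$$W_t=s''_t(i,0)\,V_{t,b_t(i)}/\hat v_i-1,$$
always taking the first row $t$ that no trial has yet read. Return $i$ if the factory outputs 1.

In all other cases the trial returns $\bot$. Stop once $\lambda$ indices have been returned, and output them. Report FAIL if the trials or the rows of $V$ run out first.

The test in the heavy branch simulates inserting a copy of a coordinate of value $1/2$ into group $g$. Its purpose is to give heavy coordinates the same unknown acceptance factor as light ones.

## 4. The output distribution

Fix $T,H,\hat v$ satisfying (3) and (4). In this section, arithmetic at query time is exact.

### 4.1 A formula for one trial

Let $P_0(m)$ be the probability that Test accepts when its coins are independent with common mean $m$. Put
$$P(m)=P_0(m)\big(1-(1-m^2)^R\big).$$
On $[-1,1]$ these functions have the following properties.

* **(P1)** $P$ is an even polynomial of degree at most $3R$. Its coefficients have absolute sum at most $4^R$.
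* **(P2)** $P$ and $P_0$ take values in $[0,1]$. The function $P_0$ is $R$-Lipschitz, $P$ is $3R$-Lipschitz, and $|P-P_0|\le\gamma$.
* **(P3)** $P(m)\le\gamma m^2$ if $|m|\le1-3\alpha$. Consequently $P(m)\le2m^2$ everywhere.
* **(P4)** $P(m)\ge1/2$ if $|m|\ge1-\alpha$.

For (P1), note that $P_0$ is even and is a sum of at most $2^R$ products of $R$ factors $(1\pm m)/2$. The Lipschitz bounds follow by coupling the coins and by the product rule. Hoeffding's inequality and (5) give $P_0(m)\le\gamma/R$ for $|m|\le1-3\alpha$, and $P_0(m)\ge1-\gamma$ for $|m|\ge1-\alpha$. The remaining claims follow because $1-(1-m^2)^R\le Rm^2$, and $(1-m^2)^R\le\gamma$ when $|m|>1-3\alpha$.

For a group $g$ and a copy $c\in g$, define
$$\rho_g=\prod_{c'\in g}\cos z_{c'},\qquad m_{g,c}=\sin z_c\prod_{c'\in g,\ c'\ne c}\cos z_{c'} .$$
Put $m_{g,c}=0$ for all other slots. With $\ell$ uniform in $[Q]$, define
$$f_{g,i}(\Pi)=\begin{cases}\dfrac BM\displaystyle\sum_{c\in g,\ c\text{ a copy of }i}P(m_{g,c}),&i\notin H,\\[3ex] \dfrac{2^p|v_i|^p}M\,\mathbb E_\ell\,P\big(\rho_g\sin(a_\ell/2)\big),&i\in H.\end{cases}\tag{7}$$

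The sum $\sum_{c\in g}m_{g,c}^2$ is the probability that exactly one of several independent events, with probabilities $\sin^2z_c$, occurs. It is therefore at most 1. By (P3) and (4), $\sum_if_{g,i}\le1$ for every finite configuration.

We may thus define *ideal outcomes* $O_1,\dots,O_B\in[n]\cup\{\bot\}$. Given $\Pi$, they are independent with $\Pr[O_g=i\mid\Pi]=f_{g,i}(\Pi)$.

**Lemma 6.** Fix any configuration $\Pi$ that the algorithm can produce, and suppose $V$ has unlimited rows. The outcomes of the $B$ trials are within total variation distance $O(n^3\gamma)$ of the ideal outcomes. For a suitable $R'=O(L)$, the query reads more than $R'$ rows of $V$ with probability $O(\gamma)$.

*Proof.* First suppose the signs are fully independent and uniform. Then
$$\mathbb Ee^{\mathbf iY_{g,r}}=\rho_g,\qquad\mathbb E\big[s_{g,r}(c)e^{\mathbf iY_{g,r}}\big]=\mathbf i\,m_{g,c},\qquad\mathbb Ee^{2\mathbf iZ_{g,r}}=\prod_{c\in g:\ \mathrm{Enc}(c)_r=1}\cos2z_c.\tag{8}$$
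For $i\in H$, put $\eta_i=v_i/\hat v_i-1$. The samples for $i$ satisfy
$$\mathbb Ee^{\mathbf iW_t}=e^{\mathbf i\eta_i}\beta_i,\qquad\text{where}\quad\beta_i=\mathbb E_{b_t}\prod_{j\ne i:\ b_t(j)=b_t(i)}\cos(v_j/\hat v_i).\tag{9}$$
The number $\beta_i$ is real. Since $|\hat v_i|\ge1/4$, (2) and (3) give
$$1-\beta_i\le\frac2B\sum_j\min(2,8v_j^2)\le16\epsilon^2 .$$

Each random quantity in (8) is a product of the form in Lemma 4. For fixed $b_t$, the quantity in (9) is a sum of two such products, one for each value of $s''_t(i,0)$. There are $O(n^3)$ expectations in all. By Lemma 4 and Markov's inequality, with probability $1-\gamma$ over $\phi$, all these identities hold within $\gamma/R$ when the expectations are taken over row seeds and bucket hashes only. Fix such a $\phi$.

All rows are now independent. Different trials use different rows, and the unread rows of $V$ remain independent and identically distributed. So the trial outcomes are independent. It suffices to show that trial $g$ returns $i$ with probability $f_{g,i}\pm O(R\gamma)$.

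*Light branch.* For a fixed slot $c$, the test accepts with probability $P(m_{g,c})\pm2\gamma$. This event is independent of the decoded word, which uses other rows.

If $|m_{g,c}|\le1-3\alpha$, then both $P(m_{g,c})$ and the probability of returning through $c$ are $O(\gamma)$.

Suppose instead that $|m_{g,c}|>1-3\alpha$. Using $1-y\le-\ln y$,
$$\cos^2z_c+\sum_{c'\in g,\ c'\ne c}\sin^2z_{c'}\le-\ln m_{g,c}^2\le7\alpha .$$
We have $|\cos2z_c+1|=2\cos^2z_c$ and $|\cos2z_{c'}-1|=2\sin^2z_{c'}$. So the last product in (8) is within $14\alpha$ of $(-1)^{\mathrm{Enc}(c)_r}$. Since $\sin^2Z=(1-\cos2Z)/2$, each bit of the word differs from $\mathrm{Enc}(c)_r$ with probability at most $8\alpha$, independently. By Hoeffding's inequality and (5), the decoder returns $c$ with probability at least $1-\gamma$.

In both cases the branch returns through $c$ with probability $P(m_{g,c})\pm O(\gamma)$. Summing over the $R$ slots of $i$, and using $P(0)=0$, gives the claim.

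*Heavy branch.* By (8), the test accepts with probability $\mathbb E_\ell P(\rho_g\sin(a_\ell/2))\pm2\gamma$. By (4) and (9),
$$\mathbb E[1-\cos W_t]\le16\epsilon^2+8\epsilon^2+\gamma\le\epsilon_0,\qquad\arg\mathbb Ee^{\mathbf iW_t}=\eta_i\pm O(\gamma).$$
So the factory outputs 1 with probability $\frac12|v_i/\hat v_i|^p\pm O(\gamma)$. Multiplying by the branch probability gives $f_{g,i}\pm O(\gamma)$.

*Rows read.* Given the past, each factory call yields a sample with probability at least $1/4$. Since $\lambda=O(L)$, the query makes $O(L)$ calls except with probability $\gamma$. By Lemma 5, the number $\nu$ of rows read by the first $j$ calls satisfies $\mathbb Ee^{\theta\nu}\le2^j$. Markov's inequality now gives $R'=O(L)$. ∎

### 4.2 The Poisson model

We compare three laws for $\Pi$, and hence for the ideal outcomes.

* $\mathbf P_k$ is the actual law.
* $\mathbf P_\infty$ is the law when the values of $h$ are fully independent.
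* $\mathbf P_*$ is the law when the $N_i$ are independent Poisson(1) variables and all groups and levels are independent and uniform.

For each configuration, the ratio $\mathbf P_\infty(\Pi)/\mathbf P_*(\Pi)$ is at most
$$\big(1+e(2R/q+2^{-R})\big)^n(1+BQ/q)^{nR}.$$
For large $q$, therefore,
$$\mathbf P_\infty\le(1+\gamma)\,\mathbf P_*\quad\text{pointwise}.\tag{10}$$
In particular, these two laws are within total variation distance $\gamma$.

Under $\mathbf P_*$, the numbers of copies with given coordinate, group and level are independent Poisson variables of mean $1/(BQ)$. So the groups, and hence the outcomes $O_g$, are independent and identically distributed. By (3) and (6),
$$\mathbb E_*\sum_{c\in g}\sin^2z_c\le\frac4B\sum_iI_p(v_i)\le4\epsilon^2.\tag{11}$$

**Lemma 7.** There is $\kappa\ge\kappa_0$, not depending on $i$, such that for all $i\in[n]$,
$$\mathbf P_*[O_g=i]=\kappa|v_i|^p/M\pm4\gamma .$$

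*Proof.* Define
$$\psi(t)=\mathbb E_*P(\rho_g\sin t),\qquad\Psi(y)=\mathbb E_\ell\,\psi(ya_\ell),\qquad\kappa=\int_0^{2^p}\psi(u^{-1/p})\,du .$$
The function $\psi$ is even and $3R$-Lipschitz, and takes values in $[0,1]$. By (P3), $\psi(t)\le\gamma$ for $|t|\le1/2$.

Let $|y|\le1/2$. By (6), $\Psi(y)=\int_0^1\psi(yu^{-1/p})\,du\pm3\gamma$. The range $u\le|2y|^p$ contributes exactly $\kappa|y|^p$, by a change of variable. On the remaining range the integrand is at most $\gamma$. Thus
$$\Psi(y)=\kappa|y|^p\pm4\gamma.\tag{12}$$

If $N$ is Poisson with mean $\nu$, then $\mathbb E[Nf(N-1)]=\nu\,\mathbb Ef(N)$ for every bounded $f$. Apply this to the number of copies of $i$ with group $g$ and level $\ell$, and sum over $\ell$:
$$\mathbb E_*\sum_{c\in g,\ c\text{ a copy of }i}P(m_{g,c})=\frac1{BQ}\sum_\ell\mathbb E_*P\big(\rho_g\sin(v_ia_\ell)\big)=\frac{\Psi(v_i)}B .$$
So $\mathbb E_*f_{g,i}=\Psi(v_i)/M$ for $i\notin H$. For $i\in H$, (7) gives $\mathbb E_*f_{g,i}=2^p|v_i|^p\,\Psi(1/2)/M$, and $2^p|v_i|^p\le M$. In both cases (12) gives the stated formula.

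It remains to bound $\kappa$. By (11) and Markov's inequality, $\rho_g^2\ge1-\sum_{c\in g}\sin^2z_c\ge1-\alpha$ with probability at least $1/2$. If $|t-\pi/2|\le\sqrt\alpha$, then also $\sin^2t\ge1-\alpha$, so (P4) gives $\psi(t)\ge1/4$. Hence $\kappa\ge\kappa_0$. ∎

Let $\omega=\mathbf P_*[O_g\ne\bot]$, so that $\omega=\kappa F/M\pm4n\gamma$. A *perfect trial* returns a sample from $\mu_x$ with probability $\omega$, and $\bot$ otherwise. By Lemma 7, the law of $O_g$ under $\mathbf P_*$ is within $O(n\gamma)$ of a perfect trial.

By (4), $M\le2B+2^{p+2}F$. So (3) gives
$$B\omega\ge\frac{\kappa_0\min(B,F)}{2+2^{p+2}}-1\ge15\lambda.\tag{13}$$

### 4.3 Limited independence suffices

A *pattern* $\pi$ is a set of pairs $(g,i)\in[B]\times[n]$ with distinct first entries. It *occurs* if $O_g=i$ for all $(g,i)\in\pi$. There are at most $(2n^2)^K$ patterns of size at most $K$.

**Lemma 8.** If $|\pi|\le K$, then
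$$\big|\mathbf P_k[\pi\text{ occurs}]-\mathbf P_\infty[\pi\text{ occurs}]\big|\le\gamma\,(6n^2)^{-K}.$$

*Proof.* The probability in question is $\mathbb E\prod_{(g,i)\in\pi}f_{g,i}$.

By (P1), each $f_{g,i}$ is a linear combination, with coefficients of absolute sum at most $R4^R\le8^R$, of terms
$$\mathbf 1[c^*\in g]\,\sin^mz_{c^*}\prod_{c\in g,\ c\ne c^*}\cos^mz_c\qquad\text{or}\qquad\prod_{c\in g}\cos^mz_c .$$
Here $c^*$ is a fixed slot and $m\le3R$ is even.

Multiplying out, $\prod_{(g,i)\in\pi}f_{g,i}$ is a linear combination, with coefficients of absolute sum at most $8^{RK}$, of terms
$$U\prod_{\text{slots }c}(1-X_c).$$
These terms have three properties:

* $U\in[0,1]$ depends on at most $2K$ fixed values of $h$.
* For $c=(i,j)$, the variable $X_c\in[0,1]$ depends only on $h(i,0)$ and $h(i,j)$.
* $X_c=0$ unless $c$ is a copy in a group of $\pi$, and then $X_c\le\frac{3R}2\sin^2z_c$.

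Let $e_j(X)$ be the $j$-th elementary symmetric polynomial of the $X_c$, and put $t=5RK$. The Bonferroni inequalities give
$$\Big|\prod_c(1-X_c)-\sum_{j<t}(-1)^je_j(X)\Big|\le e_t(X).$$
Since $k\ge2K+2t$, the expectations of $Ue_j(X)$ for $j<t$, and of $e_t(X)$, are the same under $\mathbf P_k$ and $\mathbf P_\infty$. So the two expectations of one term differ by at most $2\,\mathbb E_\infty e_t(X)$.

Now $e_t(X)\le2^{-t}\prod_c(1+2X_c)$. For a Poisson process, $\mathbb E\prod_c(1+f(c))=\exp(\mathbb E\sum_cf(c))$. Applying (10) and then (11), we get
$$\mathbb E_\infty e_t(X)\le2^{1-t}\,\mathbb E_*\prod_{(g,i)\in\pi}\ \prod_{c\in g}\big(1+3R\sin^2z_c\big)\le2^{1-t}e^{12\epsilon^2RK}\le2^{1-t+RK}.$$
The total difference is at most $8^{RK}\cdot2^{2-t+RK}=4\cdot2^{-RK}$. By (5), this is at most $\gamma(6n^2)^{-K}$. ∎

Put $G=\min(B,\lceil R/\omega\rceil)$.

**Lemma 9.** The laws of $(O_1,\dots,O_G)$ under $\mathbf P_k$ and $\mathbf P_\infty$ are within total variation distance $4\gamma$.

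*Proof.* Identify $(O_1,\dots,O_G)$ with the pattern $S=\{(g,O_g):g\le G,\ O_g\ne\bot\}$. For any event $\mathcal E$, Möbius inversion gives
$$\mathbf 1_{\mathcal E}(S)=\sum_{\pi\subseteq S}w_\pi,\qquad w_\pi=\sum_{\pi'\subseteq\pi}(-1)^{|\pi\setminus\pi'|}\mathbf 1_{\mathcal E}(\pi'),\qquad|w_\pi|\le2^{|\pi|}.$$
Truncate the first sum to $|\pi|<K$. By Lemma 8, the expectations of the truncated sum under the two laws differ by at most $\gamma$.

The truncation error is zero if $|S|<K$. Otherwise, since $\binom{|S|}j\le\binom{|S|}K\binom Kj$, it is at most
$$1+\sum_{j<K}2^j\binom{|S|}j\le3^K\binom{|S|}K=:D .$$

If $K=B+1$, then $D=0$ always. If $K=40R$, then (10) and $G\omega\le2R$ give
$$\mathbb E_\infty D\le2\cdot3^K\frac{(2R)^K}{K!}\le2\Big(\frac{6e}{40}\Big)^K\le\gamma .$$
Finally, $\binom{|S|}K$ counts the patterns of size $K$ contained in $S$. So Lemma 8 gives $\mathbb E_kD\le\mathbb E_\infty D+\gamma\le2\gamma$. Adding the three errors proves the lemma. ∎

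**Proposition 10.** With exact arithmetic, the output is within total variation distance $O(n^3\gamma)$ of a law
$$(1-\delta')\,\mu_x^{\otimes\lambda}+\delta'\cdot\mathrm{FAIL},\qquad\delta'\le4^{-\lambda}.\tag{14}$$

*Proof.* Apply Lemma 6, Lemma 9, (10) and Lemma 7, in that order. With unlimited rows of $V$, the first $G$ actual trials are within $O(n^3\gamma)$ of $G$ independent perfect trials.

If $G=B$, these trials determine the output. If $G<B$, then $G\omega\ge R\ge2\lambda$. In that case $G$ perfect trials contain $\lambda$ successes, and so determine the output, except with probability $e^{-R/8}\le\gamma$.

The indices returned by perfect trials are independent samples from $\mu_x$, independent of which trials succeed. By (13) and the Chernoff bound, $B$ perfect trials have fewer than $\lambda$ successes with probability at most $e^{-15\lambda/8}\le4^{-\lambda}$.

Limiting $V$ to $R'$ rows costs $O(\gamma)$, by Lemma 6. Averaging over $T,H,\hat v$ preserves the form (14), and the failure of (3) or (4) costs at most $2\gamma$. ∎

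## 5. Resources, and proof of Theorem 1

**Space.** The counters, the row seeds and the two auxiliary sketches take $O(BL)$ words. The maps $\phi_j$, the code and the tables take $O(L)$ words. The polynomial $h$ and the buffers described next take $O(k)$ words, and $k\le12R(B+1)=O(BL)$. The total is $O(BL^2)=O(B_p(\lambda)\log^2n)$ bits.

**Update time.** The auxiliary sketches and $V$ are updated directly in $O(L)$ time.

For $Y$ and $Z$, consider a copy $c$ whose hash value is known. Each of the following steps takes $O(L)$ time:

* computing $\Phi_c$ and $\mathrm{Enc}(c)$;
* computing $a_\ell$, by range reduction and $O(L)$ terms of the series for the logarithm and the exponential;
* updating the $2R$ counters of its group.

To obtain the hash values, collect the updates in batches of $k$. Sort each batch and merge updates to the same coordinate. Use multipoint evaluation to find $h(i,0)$ for the coordinates in the batch, and then again to find $h(i,j)$ for their copies.

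A batch involves at most $k$ numbers $N_i$. They are independent, and each is stochastically dominated by a Poisson(1) variable. So their sum exceeds $3k$ with probability at most $e^{(e-1)k-3k}\le\gamma$. If this ever happens, stop and report FAIL. This changes the output law by at most $n^{C_0}\gamma$.

Otherwise a batch takes $k\,\mathrm{polylog}(k)+O(kL)$ time. This is $O(kL)$, because $k=O(L^2)$. Spread this work over the next $k$ updates while a second buffer fills. Every update then takes $O(L)$ time in the worst case.

**Query time and precision.** The query first processes the remaining buffered updates and computes $T,H,\hat v$. It then runs at most $B$ trials. Each takes $\mathrm{polylog}(n)$ time, with prefix sums used to choose the branch.

The stored counters are exact. The query makes at most $n^2$ random binary decisions. Each decision probability can be computed within $\gamma/n^2$ in $\mathrm{polylog}(n)$ time using $O(L)$-bit numbers. This includes the factory: with at most $R'$ samples it performs $O(L)$ additions and multiplications of bounded numbers, so rounding errors grow by a factor of at most $2^{O(L)}$. Finite precision therefore changes the output law by $O(\gamma)$.

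**Conclusion.** By Proposition 10, the implemented algorithm is within
$$O\big((n^3+n^{C_0})\gamma\big)=O(n^{-C-1})$$
of a law of the form (14). Since $2^{-\lambda}\ge(2n)^{-C}$, it fails with probability at most $4^{-\lambda}+O(n^{-C-1})\le2^{-\lambda}$. It succeeds with probability at least $1/2$, so its law conditioned on success is within $O(n^{-C-1})\le n^{-C}$ of $\mu_x^{\otimes\lambda}$. This proves Theorem 1. ∎
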